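\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ft}{\mathfrak{t}}
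\newcommand{\str}{\mathrm{Tr}_{\mathrm{s}}}
\DeclareMathOperator{\td}{Td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}

\title[Invariant Analytic Torsion and Reduction]{Invariant Analytic Torsion and Symplectic Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a compact connected Lie group $G$ act on a polarized K\"ahler manifold. We show that the equivariant holomorphic torsion defines a distribution on a maximal torus, and we compute it modulo boundary values of rational functions. We then compare the Quillen metric of the $G$-invariant Dolbeault complex with the Quillen metric of the symplectic reduction. For high powers of the polarization, the logarithm of their ratio is the sum of a quasi-polynomial and of the derivative at zero of an explicit Dirichlet series. This series records the failure of ``quantization commutes with reduction'' for Adams operations. We deduce the full asymptotic expansion of the invariant torsion, and an exact reduction theorem for the relative Quillen metric of a unitary flat bundle.
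\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The analytic torsion of Ray and Singer \cite{RS} is the correction which turns the $L^2$ metric on the determinant of the cohomology into the Quillen metric. Quillen metrics obey exact formulas: the anomaly formula of Bismut, Gillet and Soul\'e \cite{BGS}, the immersion formula of Bismut and Lebeau \cite{BL}, and the arithmetic Riemann-Roch theorem of Gillet and Soul\'e \cite{GS}. When a compact Lie group $G$ acts, there is an equivariant torsion $T_g$ for each $g\in G$ \cite{K93}. Bismut \cite{B95} proved the corresponding immersion formula, from which K\"ohler and R\"ossler \cite{KR1} derived their fixed point formula in Arakelov geometry.

The function $g\mapsto T_g$ is singular wherever the fixed point set jumps. Its singularities along one-parameter subgroups are described by the comparison formula of Bismut and Goette \cite{BG}, which Li \cite{Li} has recently extended to the equivariant torsion forms of Ma \cite{Ma}. As $z\to0$, the expansion of $T_{ge^{zK}}$ contains terms $z^{-j}$ and $z^{-j}\log z^2$. Thus $T_g$ is in general not integrable on $G$, and these results do not determine the torsion of the $G$-invariant part of the Dolbeault complex.

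This invariant part is the subject of the principle that quantization commutes with reduction. Its cohomology is that of the symplectic quotient $X_G$, by the work of Guillemin-Sternberg \cite{GuS}, Meinrenken \cite{Me}, Tian-Zhang \cite{TZ}, Zhang \cite{Z} and Teleman \cite{Tel}. The identification does not preserve the $L^2$ metrics. The discrepancy was studied asymptotically by Charles \cite{Ch}, Hall-Kirwin \cite{HK} and Ma-Zhang \cite{MZ}.

The purpose of this article is to compare the two Quillen metrics, for an arbitrary compact connected group $G$. We know of no earlier comparison of this kind, even for the circle.

We now state the results. Let $X$ be a compact connected complex manifold of dimension $n$. Let $L$ be a positive Hermitian line bundle on $X$, whose first Chern form we take as K\"ahler form. Let $E$ be a holomorphic Hermitian vector bundle, and put $E_p=L^p\otimes E$. Let $G$ be a compact connected Lie group which acts holomorphically and isometrically on $X$, $L$, $E$. We denote by $\mathfrak g$ its Lie algebra and by $\TT$ a maximal torus.

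Let $\Box=(\overline\partial+\overline\partial^*)^2$ act on $\Omega^{0,\bullet}(X,E)$. Let $N$ be the number operator, and let $P^\perp$ be the orthogonal projection onto $(\ker\Box)^\perp$. For $\re s>n$, set
\begin{equation}\label{zeta}
\zeta(s,E)(g)=-\str\big[Ng\,\Box^{-s}P^\perp\big].
\end{equation}
For fixed $g$, the derivative of \eqref{zeta} at $s=0$ is $T_g(E)$.

We write $\chi_g$ for the holomorphic Lefschetz number, $\chi(\cdot)^G$ for the invariant Euler characteristic, and $\psi^k$ for the Adams operations. Set
\begin{equation}\label{Z}
Z(s,E)(g)=\sum_{k\geq1}k^{-s}\,\chi_g\big(X,E\otimes\psi^k(TX-T^*X)\big).
\end{equation}
A distribution on $\TT$ is called \emph{rational} if it is a finite sum of boundary values of rational functions whose denominators are products of binomials $1-g^\alpha$ (cf. Section \ref{s:rat}). The Fourier coefficients of such a distribution are piecewise quasi-polynomial.

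\begin{theorem}\label{thm:dist}
As distributions on $\TT$, $\zeta(s,E)$ and $Z(s,E)$ extend meromorphically to $\re s>-1$, and are holomorphic at $s=0$. The distribution $\cT(E)=\zeta'(0,E)$ coincides with $T_g(E)$ on a dense open set, and
\begin{equation}
\cT(E)-Z'(0,E)\quad\text{is a rational distribution.}
\end{equation}
\end{theorem}

By Weyl's integration formula, the zeta function of the complex $\Omega^{0,\bullet}(X,E)^G$ is then holomorphic at $0$. Its derivative $T^G(E)$ at $0$ is the \emph{invariant analytic torsion}. If $|\cdot|$ is the $L^2$ metric on $\det H^\bullet(X,E)^G$, the invariant Quillen metric is
\begin{equation}
\|\cdot\|_{Q,G}^2=|\cdot|^2\exp T^G(E).
\end{equation}

Let $\mu:X\to\mathfrak g^*$ be the moment map of $L$.

\smallskip
\noindent\textbf{Assumption (*)}: The set $\mu^{-1}(0)$ is nonempty, and $G$ acts freely on it.
\smallskip

Then $X_G=\mu^{-1}(0)/G$ is a K\"ahler manifold, and each equivariant bundle $F$ descends to a bundle $F_G$. As in \cite{TZ}, \cite{MZ}, we multiply the induced metric of $E_G$ by the volume of the orbits. For large $p$, the higher cohomology groups vanish, and by \cite{GuS}, \cite{Z}, restriction gives an isomorphism
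\begin{equation}\label{GSiso}
\varrho_p:H^0(X,E_p)^G\to H^0(X_G,L_G^p\otimes E_G).
\end{equation}
Let $\|\cdot\|_{Q,X_G}$ be the Quillen metric on the determinant of the right-hand side. We identify the two determinant lines by $\varrho_p$, and we put
\begin{equation}
\delta_p(E)=\log\big(\|\cdot\|^2_{Q,G}\big/\|\cdot\|^2_{Q,X_G}\big).
\end{equation}

Consider the virtual equivariant bundle $\Theta=TX-T^*X+\mathfrak g_\cc$, and set
\begin{equation}\label{defect}
\fz_p(s)=\sum_{k\geq1}k^{-s}\Big(\chi\big(X,E_p\otimes\psi^k\Theta\big)^G-\chi\big(X_G,(E_p\otimes\psi^k\Theta)_G\big)\Big).
\end{equation}
This series depends only on equivariant topological data. It is a finite combination of Hurwitz zeta functions, and it is holomorphic at $0$. For fixed $k$, its $k$-th coefficient vanishes when $p$ is large, by \eqref{GSiso}. In general it does not vanish when $k$ is comparable to $p$.

Recall that a quasi-polynomial is a polynomial in $p$ with periodic coefficients. Our main result is the following.

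\begin{theorem}\label{thm:main}
Under \textbf{Assumption (*)}, there are $p_0\in\nn$ and a quasi-polynomial $q$ such that for all $p\geq p_0$,
\begin{equation}\label{main}
\delta_p(E)=\fz_p'(0)+q(p).
\end{equation}
\end{theorem}

There is no error term in \eqref{main}. Theorem \ref{thm:general} is a version which needs no assumption on the action, and which covers singular reductions. We do not obtain a closed formula for $q$, nor the optimal bound on its degree.

As a first consequence, we obtain the invariant analogue of the expansions of Bismut-Vasserot \cite{BV} and Finski \cite{Fi}. For the asymptotics of $T_g$ with $g$ fixed, see \cite{Tes}.

\begin{theorem}\label{thm:asy}
Under \textbf{Assumption (*)}, $\fz_p(0)$ is a quasi-polynomial for large $p$. There are $d\in\nn$ and periodic functions $b_j$ such that, as $p\to+\infty$, we have the full asymptotic expansion
\begin{multline}\label{asy}
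T^G(E_p)-T(X_G,L_G^p\otimes E_G)\\
\sim\Big(\frac{\dim G}{2}\dim H^0(X,E_p)^G-\fz_p(0)\Big)\log p+\sum_{j\leq d}b_j(p)\,p^j .
\end{multline}
\end{theorem}

Together with \cite[Theorem 1.1]{Fi} applied to $X_G$, this gives the full expansion of $T^G(E_p)$. Unlike the invariant Bergman kernel, the invariant torsion is not governed by the reduction. In the examples of Section \ref{s:ex}, $X_G$ is a point and $T^G(E_p)$ is of order $p\log p$.

The second consequence concerns the invariant first considered by Ray and Singer, namely the torsion of a flat bundle relative to the trivial one. A unitary flat bundle $F$ on $X$ is $G$-equivariant by parallel transport along the orbits (cf. Section \ref{s:flat}). For the relative Quillen metric, quantization commutes with reduction exactly.

\begin{theorem}\label{thm:flat}
Under \textbf{Assumption (*)}, if $F$ is a unitary flat bundle, then for all large $p$,
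\begin{equation}
\delta_p(E\otimes F)=\rk(F)\,\delta_p(E).
\end{equation}
\end{theorem}

The proof has to deal with two difficulties. The first is that Bismut's immersion formula holds pointwise on the group. It therefore gives no information on the part of $\cT(E)$ supported on the singular set. We use the heat kernel to show that the coefficients of such a part are necessarily rational, and we conclude by induction on the dimension of the support.

The second difficulty is that, if $G$ is not abelian, the determinant of the invariants is not built from the determinants of the weight spaces in an obvious way. We compute the discrepancy with Jantzen's sum formula and the Grosshans filtration over $\zz$. This is the origin of the summand $\mathfrak g_\cc$ in $\Theta$.

Several ingredients have antecedents. Isotypic heat traces were studied by Br\"uning and Heintze \cite{BH}. Series of the type \eqref{Z} occur in K\"ohler's formula for symmetric spaces \cite{K95}, and Kaiser and K\"ohler \cite{KK} related them to Jantzen's formula on flag varieties. Spaces close to our rational distributions are used by De Concini, Procesi and Vergne \cite{DPV}. The pointwise step in Section \ref{s:reg} follows the method of \cite{KR1}.

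The paper is organized as follows. In Section \ref{S1}, we give a criterion for a distribution to be rational. In Section \ref{S2}, we study \eqref{zeta} and \eqref{Z} as distributions. In Section \ref{S3}, we prove Theorem \ref{thm:dist}, in a form which is uniform in $p$. In Section \ref{S4}, we compute Gram determinants of invariant polynomials. In Section \ref{S5}, we prove Theorem \ref{thm:main}. In Section \ref{S6}, we prove Theorems \ref{thm:asy} and \ref{thm:flat}, and we give two examples.

Throughout, we write $a_p\doteq b_p$ if $a_p-b_p$ is a quasi-polynomial for large $p$.

\section{Rational Distributions on a Torus}\label{S1}

In Section \ref{s:rat}, we define rational distributions. In Section \ref{s:tame}, we introduce a local condition on sequences of distributions. In Section \ref{s:crit}, we show that under this condition, rationality can be checked on a dense open set.

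\subsection{Boundary values}\label{s:rat}

Let $\ft$ be the Lie algebra of $\TT$, and let $\Lambda$ be its character lattice. We write $g^\alpha$ for the value of $\alpha\in\Lambda$ at $g\in\TT_\cc$, so that $(e^K)^\alpha=e^{i\langle\alpha,K\rangle}$. Haar measures have mass $1$.

Let $\cK(\TT)$ be the algebra generated by the characters and by the functions $(1-g^\alpha)^{-1}$, $\alpha\neq0$. It is stable under translation by elements of finite order, because $1-\epsilon x$ divides $1-x^e$ if $\epsilon^e=1$.

Let $r\in\cK(\TT)$, and let $\eta\in\ft$ be such that $\langle\alpha,\eta\rangle\neq0$ for each $\alpha$ in the denominator of $r$. Then the limit
\begin{equation}
r^\eta=\lim_{\varepsilon\downarrow0}r(ge^{i\varepsilon\eta})
\end{equation}
exists as a distribution. Its Fourier series is obtained by expanding each factor as a geometric series. A \emph{rational distribution} is a finite sum of such $r^\eta$, where $\eta$ may vary.

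A function on $\zz^d$ is \emph{piecewise quasi-polynomial} if $\zz^d$ is a finite union of sets, each defined by finitely many integral affine inequalities and congruences, on which the function is polynomial. We will use the following classical fact on vector partition functions (cf. \cite{St}). If $P$ is a Laurent polynomial and if the $\alpha_i\in\zz^d$ lie in an open half-space, then the coefficients of $P(z)\prod_i\sum_{j\geq0}z^{j\alpha_i}$ are piecewise quasi-polynomial. This applies to the Fourier coefficients of $r^\eta$.

By a \emph{coset} we mean a set $H=g_0H_0$, where $H_0\subset\TT$ is a subtorus and $g_0$ has finite order. Closed subgroups of $\TT$, and intersections of cosets, are finite unions of cosets. A \emph{generic part} of $H$ is the complement of finitely many cosets strictly contained in $H$. We define $\cK(H)$ by translating $\cK(H_0)$.

Our sequences are indexed by the integers $p\geq p_0$, and $p_0$ may be increased finitely many times.

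\begin{definition}
Let $\cE(H)$ be the vector space spanned by the sequences $p^ah^{p\nu}r(h)$, with $a\in\nn$, $\nu\in\Lambda$, $r\in\cK(H)$. Let $\cD$ be the vector space spanned by the sequences $p^ag^{p\nu}u$, where $u$ is a rational distribution on $\TT$.
\end{definition}

If $(u_p)\in\cD$, the $m$-th Fourier coefficient of $u_p$ is piecewise quasi-polynomial in $(p,m)$. For fixed $m$, it is therefore a quasi-polynomial for large $p$.

\subsection{Tame sequences}\label{s:tame}

Let $H=g_0H_0\neq\TT$ be a coset. We fix a subtorus $\TT'$, with Lie algebra $\ft'$, such that $\TT=H_0\times\TT'$. Points near $H$ are written $he^K$, with $h\in H$, $K\in\ft'$.

A germ $w$ of distribution at $0\in\ft'$ is called \emph{negligible} if
\begin{equation}
\lim_{\varepsilon\downarrow0}\big\langle w,\psi(K/\varepsilon)\big\rangle=0\qquad\text{for all }\psi\in\mathscr C_c^\infty(\ft').
\end{equation}
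Bounded functions are negligible. A negligible germ supported at $0$ vanishes.

If $u$ is a distribution on $\TT$ and $\phi\in\mathscr C^\infty(H)$, we denote by $u_\phi$ the germ at $0$ of $\int_Hu(he^K)\phi(h)dh$.

\begin{definition}
A sequence $(u_p)$ of distributions is \emph{tame along $H$} if there are a generic part $H^\circ$, finitely many $e_a\in\cE(H)$ without poles on $H^\circ$, and germs $w_a$, such that for all $p$ and all $\phi\in\mathscr C_c^\infty(H^\circ)$,
\begin{equation}\label{tame}
u_{p,\phi}-\sum_a\Big(\int_He_{a,p}\,\phi\Big)w_a\quad\text{is negligible.}
\end{equation}
It is \emph{tame} if it is tame along every coset $H\neq\TT$.
\end{definition}

No uniformity in $p$ is required of the negligible terms. Tame sequences form a vector space, which contains every sequence of continuous functions.

\begin{lemma}\label{lem:model}
Suppose that near $H^\circ$, $u_p$ is the sum of a locally bounded function and of finitely many terms
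\begin{equation}\label{model}
\int_YA_p(h,K,y)\,U(K,y)\,dy.
\end{equation}
Here $Y$ is a compact manifold, $U$ is a distribution near $\{0\}\times Y$ which does not depend on $p$, and $A_p$ is smooth. Suppose that each $\partial_K^\beta A_p(h,0,y)$ is a finite sum of products of elements of $\cE(H)$, without poles on $H^\circ$, by smooth functions on $Y$. Then $(u_p)$ is tame along $H$.
\end{lemma}

\begin{proof}
Let $l$ be the order of $U$. The Taylor polynomial of degree $l$ of $A_p$ in the variable $K$ gives the sum in \eqref{tame}. After integration against $\phi$, the remainder is a smooth function $R(K,y)$ which vanishes to order $l+1$ at $K=0$. The $\mathscr C^l$ norm of $R(K,y)\psi(K/\varepsilon)$ is $\cO(\varepsilon)$, so its contribution is negligible.
\end{proof}

\begin{lemma}\label{lem:Dtame}
Every $(u_p)\in\cD$ is tame. Moreover, for $\phi$ supported in a suitable generic part of $H$, the function $\langle u_{p,\phi},\psi(K/\varepsilon)\rangle$ is a polynomial in $\varepsilon^{-1}$, up to $o(1)$.
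\end{lemma}

\begin{proof}
Take $u_p=p^ag^{p\nu}r^\eta$. Let $1-g^{\beta_1},\dots,1-g^{\beta_l}$ be the factors of the denominator of $r$ which vanish identically on $H$. The other factors have no zero on some generic part $H^\circ$. Near $H^\circ$ we then have $u_p=A_p(h,K)U(K)$, where $A_p$ is as in Lemma \ref{lem:model} and $U$ is a boundary value of $\prod_j\langle\beta_j,K\rangle^{-1}$. This proves the first assertion. The second follows from Taylor's formula, since $U$ is homogeneous of degree $-l$.
\end{proof}

\subsection{A criterion for rationality}\label{s:crit}

\begin{theorem}\label{thm:crit}
Let $(u_p)$ be a tame sequence. If it coincides with an element of $\cE(\TT)$ on a generic part of $\TT$ which does not depend on $p$, then $(u_p)\in\cD$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:Dtame}, we may subtract elements of $\cD$ from $(u_p)$. After subtracting a boundary value, all the $u_p$ are supported in a fixed finite union $\Sigma$ of cosets of dimension at most $d<\dim\TT$. We argue by induction on $d$. If $\Sigma$ is empty, there is nothing to prove.

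Let $H$ be one of these cosets, of dimension $d$. We shrink $H^\circ$ so that it does not meet the other ones. Then for $\phi\in\mathscr C_c^\infty(H^\circ)$, the germ $u_{p,\phi}$ is supported at $0$.

The negligible germs and the germs supported at $0$ form two subspaces with zero intersection. So there is a linear projection $\Pi$ onto the second subspace which kills the first one. Applying $\Pi$ to \eqref{tame}, we get
\begin{equation}
u_{p,\phi}=\sum_a\Big(\int_He_{a,p}\,\phi\Big)\Pi w_a.
\end{equation}
Choose a boundary value $e_{a,p}^\eta$ of $e_{a,p}$ on $H$, and set $v_{H,p}=\sum_ae_{a,p}^\eta\otimes\Pi w_a$. This distribution is supported in $H$, and it equals $u_p$ near $H^\circ$.

We claim that $(v_{H,p})\in\cD$. On a circle, the Dirac mass at $1$ is the difference of the two boundary values of $(1-x)^{-1}$. Hence $r^\eta\otimes\partial^\beta\delta_0$ is a rational distribution for $r\in\cK(H)$. Moreover $h^{p\nu}=g^{p\nu}e^{-ip\langle\nu,K\rangle}$, and $e^{-ip\langle\nu,K\rangle}\partial^\beta\delta_0$ is a combination of derivatives of $\delta_0$ whose coefficients are polynomials in $p$. This proves the claim.

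Now $u_p-\sum_Hv_{H,p}$ is tame, and it is supported in a fixed finite union of cosets of dimension less than $d$. We conclude by induction.
\end{proof}

\section{Zeta Functions as Distributions}\label{S2}

In Section \ref{s:powers}, we recall a lemma on complex powers. In Section \ref{s:heat}, we show that the Laurent coefficients of $\zeta(s,E_p)$ are tame. In Section \ref{s:nopole}, we show that there is no pole at $0$. In Section \ref{s:adams}, we treat the series \eqref{Z}.

In this section, $L$ may be any equivariant Hermitian holomorphic line bundle, and $X$ may carry any invariant K\"ahler metric. Statements on a single bundle $E$ are obtained by taking $L$ trivial.

\subsection{Complex powers}\label{s:powers}

\begin{lemma}\label{lem:powers}
Let $u$ be a real analytic map from an open subset of $\rr^d$ to $\rr^e$. Let $(a_{ij}(\varepsilon,x))$ be a smooth positive definite matrix, and put $Q_\varepsilon=\sum a_{ij}u_iu_j$. Then locally, $Q_\varepsilon^z$ extends from $\re z>0$ to a meromorphic function of $z\in\cc$, with values in the distributions depending smoothly on $\varepsilon$.
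\end{lemma}

\begin{proof}
This is Atiyah's argument \cite{At}. We may assume that $u$ does not vanish identically. By Hironaka's theorem, there is a proper analytic map $\pi$, which is an isomorphism over $\{u\neq0\}$, such that locally $|u\circ\pi|^2$ is a unit times a monomial $y^{2\beta}$. Each $u_i\circ\pi$ is then divisible by $y^\beta$. So $Q_\varepsilon\circ\pi$ is $y^{2\beta}$ times a positive smooth function. We are reduced to integrals of $y^{2z\beta}$ against smooth functions on an orthant, and these are continued by integration by parts.
\end{proof}

The action of $\TT$ on $X$ is real analytic. In a holomorphic chart, the squared distance has the form $d(x,x')^2=\sum a_{ij}(x,x')(x'-x)_i(x'-x)_j$, with $(a_{ij})$ smooth and positive definite. So Lemma \ref{lem:powers} applies to $d(x,gx)^2$ where this function is small.

For $a\geq0$, $\re z>0$, $z\notin\nn$, we have
\begin{equation}\label{U}
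U(z,a):=\int_0^1t^{z-1}e^{-a/t}dt=\Gamma(-z)a^z+\sum_{l\geq0}\frac{(-a)^l}{l!\,(z-l)}.
\end{equation}
Therefore $U(z,d(x,gx)^2/2)$ is also a meromorphic family of distributions.

\subsection{The heat trace near a coset}\label{s:heat}

\begin{proposition}\label{prop:heat}
The distribution $\zeta(s,E_p)$ extends meromorphically to $\re s>-1$. Each of its Laurent coefficients at $s=0$ forms a tame sequence. On a generic part of $\TT$, it is holomorphic at $0$, its derivative at $0$ is $T_g(E_p)$, and its value at $0$ lies in $\cK(\TT)$.
\end{proposition}

\begin{proof}
Put $\theta_p(t,g)=\str[Nge^{-t\Box}]$. Then $\zeta(s,E_p)$ differs from
\begin{equation}\label{mellin}
-\frac1{\Gamma(s)}\int_0^1t^{s-1}\theta_p(t,g)\,dt
\end{equation}
by an entire function of $s$ with values in the continuous functions on $\TT$.

By the small time expansion of the heat kernel \cite[Theorems 2.26, 2.30]{BGV}, for each $p$ we have, uniformly in $g$,
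\begin{equation}\label{param}
\theta_p(t,g)=\sum_{j=0}^nt^{j-n}\int_Xe^{-d(x,gx)^2/2t}a_{j,p}(g,x)\,dv_X(x)+\cO(t).
\end{equation}
Here $a_{j,p}(g,x)=\str[Ng\,\Phi_{j,p}(g^{-1}x,x)]$, and the $\Phi_{j,p}$ are smooth and supported near the diagonal. In the radial trivialization of $L$, the operator $\Box$ is a polynomial in $p$. So by the transport equations, $\Phi_{j,p}$ is the $p$-th power of the parallel transport of $L$, times a polynomial in $p$. The meromorphic continuation follows from \eqref{U}--\eqref{param}.

Let $H$ be a coset, and let $X^H$ be the set of points fixed by all its elements. The action of $\TT$ has finitely many isotropy groups. So there is a generic part $H^\circ$ such that $X^h=X^H$ for $h\in H^\circ$. Let $h$ vary in a compact subset of $H^\circ$, let $K$ be small, and put $g=he^K$. Up to $\cO(t^\infty)$, the integrals in \eqref{param} then localize near $X^H$.

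Let $Y$ be a component of $X^H$, of dimension $n_Y$. We write $x=\exp_y(w)$, with $y\in Y$ and $w$ normal to $Y$. The normal bundle splits orthogonally into subbundles on which $h$ acts by characters $h^\alpha\neq1$.

For fixed $y$, the function $\varphi(w)=d(x,gx)^2/2$ is invariant under $w\mapsto hw$, since $h$ is an isometry which commutes with $g$. As $h-1$ is invertible on the normal bundle, $w=0$ is a critical point of $\varphi$. The critical value $d(y,e^Ky)^2/2$ does not depend on $h$. For $K=0$, the Hessian is
\begin{equation}\label{hess}
\sum_\alpha(1-h^\alpha)(1-h^{-\alpha})|w_\alpha|^2,
\end{equation}
which is positive definite. Hence for small $K$, the function $\varphi$ is strictly convex near $0$. Laplace's method in the variable $w$ gives
\begin{equation}\label{laplace}
\theta_p(t,he^K)=\sum_Y\sum_{j=0}^{n_Y}t^{j-n_Y}\int_Ye^{-d(y,e^Ky)^2/2t}A_{j,p}(h,K,y)\,dv_Y(y)+\cO(t).
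\end{equation}
Each $A_{j,p}$ is the product of $\det(\mathrm{Hess}\,\varphi)^{-1/2}$ and of a polynomial in the inverse Hessian and in the $w$-derivatives at $0$ of $\varphi$, of the $a_{i,p}$ and of the volume density. It is linear in the $a_{i,p}$.

We trivialize the bundles by parallel transport along the normal geodesics. Then $h$ acts linearly on $w$, and it acts on the fibers as it does over $y$. Let $h^\nu$ be its action on $L|_Y$. The Taylor coefficients of $\varphi$ at $(K,w)=(0,0)$ are finite sums of characters of $h$, with coefficients smooth in $y$. The same holds for $h^{-p\nu}a_{i,p}$, with coefficients which are also polynomial in $p$.

By \eqref{hess}, at $K=0$ the inverse Hessian has its eigenvalues in $\cK(H)$. So does $\det(\mathrm{Hess}\,\varphi)^{-1/2}$, because each eigenvalue has even real multiplicity. It follows that $A_{j,p}$ satisfies the assumption of Lemma \ref{lem:model}.

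By \eqref{mellin} and \eqref{laplace}, near $H^\circ$ we have
\begin{multline}\label{localzeta}
\zeta(s,E_p)(he^K)=-\frac1{\Gamma(s)}\sum_{Y,j}\int_YA_{j,p}(h,K,y)\,U\Big(s+j-n_Y,\frac{d(y,e^Ky)^2}2\Big)dv_Y(y)\\
+\text{a continuous function, holomorphic in }s\text{ near }0.
\end{multline}
So the Laurent coefficients are tame, by Lemma \ref{lem:model}.

Finally take $H=\TT$. Then \eqref{laplace} is an expansion in integral powers of $t$, locally uniform on a generic part of $\TT$, whose coefficients lie in $\cK(\TT)$. The kernel of $\Box$ contributes a trigonometric polynomial to the value at $s=0$. This gives the last assertion.
\end{proof}

\subsection{Regularity at $s=0$}\label{s:nopole}

\begin{proposition}\label{prop:nopole}
The distribution $\zeta(s,E)$ is holomorphic at $s=0$.
\end{proposition}

\begin{proof}
Let $\zeta^{(i)}$ be the coefficient of $s^i$. By Proposition \ref{prop:heat} and Theorem \ref{thm:crit}, $\zeta^{(0)}$ is a rational distribution.

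Fix a coset $H\neq\TT$, a function $\phi$ supported in a small enough generic part of $H$, and $\psi\in\mathscr C_c^\infty(\ft')$. Let $K^X$ be the vector field generated by $K$. In a chart,
\[
e^{\varepsilon K}y-y=\varepsilon\Big(\int_0^1d(e^{\tau\varepsilon K})_y\,d\tau\Big)K^X(y).
\]
So for small $\varepsilon$, the function $\varepsilon^{-2}d(y,e^{\varepsilon K}y)^2$ is a positive definite quadratic form in $K^X(y)$, with coefficients smooth in $(\varepsilon,K,y)$.

We replace $K$ by $\varepsilon K$ in \eqref{localzeta}. Using \eqref{U}, Lemma \ref{lem:powers} and Taylor's formula in $\varepsilon$, we get
\begin{equation}\label{scaling}
\big\langle\zeta(s,E)_\phi,\psi(K/\varepsilon)\big\rangle=\sum_{a=0}^{2n}\varepsilon^{2s-a}B_a(s)+o(1).
\end{equation}
Here the $B_a$ are meromorphic, and the estimate holds for each Laurent coefficient at $0$.

If some $B_a$ had a pole of order $l\geq1$ at $0$, the coefficient of $s^0$ in \eqref{scaling} would contain a nonzero multiple of $\varepsilon^{-a}(\log\varepsilon)^l$. This contradicts Lemma \ref{lem:Dtame} for $\zeta^{(0)}$. Hence $\zeta^{(i)}_\phi$ is negligible for $i<0$.

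For $i<0$, the distribution $\zeta^{(i)}$ is supported in a finite union of proper cosets. If $H$ is one of them, of maximal dimension, then for generic $\phi$ as above, $\zeta^{(i)}_\phi$ is negligible and supported at $0$. So $\zeta^{(i)}$ vanishes near a generic part of $H$. By induction on the dimension, $\zeta^{(i)}=0$.
\end{proof}

\subsection{The series of Adams operations}\label{s:adams}

Let $F$ be a virtual equivariant bundle, and let $F_\alpha$ be its component of weight $\alpha$ over $X^\TT$. The fixed point formula \cite{AS} gives, for $k\geq0$,
\begin{equation}\label{lef}
\begin{split}
&\chi_g(X,E_p\otimes\psi^kF)=\sum_{\alpha,j}k^jg^{k\alpha}e_{\alpha,j,p}(g),\\
&e_{\alpha,j,p}(g)=\int_{X^\TT}\td_g(TX)\ch_g(E_p)\ch^{[j]}(F_\alpha).
\end{split}
\end{equation}
The sum is finite and $e_{\alpha,j}\in\cE(\TT)$. The left-hand side is a trigonometric polynomial. So \eqref{lef} remains true, as an identity of distributions, if we replace the $e_{\alpha,j,p}$ by their boundary values in a fixed direction $\eta$. In particular, the Fourier coefficients of \eqref{lef} are piecewise quasi-polynomial in $(p,k)$.

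Let $\Li_s(x)=\sum_{k\geq1}k^{-s}x^k$. Near each point $x\neq1$ of the unit circle, it extends holomorphically in $x$ and in $s\in\cc$. For $x=1$, it is the Riemann zeta function.

From now on take $F=TX-T^*X$. For generic $g$, Bismut's class $R_g$ is given by (cf. \cite[Definition 3.6]{KR1})
\begin{equation}\label{Rgenus}
R_g(TX)=\sum_{\alpha,j}\Big(\frac{\partial}{\partial s}\Big|_{s=0}\Li_{s-j}(g^\alpha)+\Li_{-j}(g^\alpha)\sum_{l=1}^j\frac1{2l}\Big)\ch^{[j]}(F_\alpha).
\end{equation}

\begin{proposition}\label{prop:adams}
The distribution $Z(s,E_p)$ extends meromorphically to $\cc$, and is holomorphic at $0$. The sequence $Z'(0,E_p)$ is tame. On a generic part of $\TT$,
\begin{equation}\label{ZR}
Z'(0,E_p)-\int_{X^\TT}\td_g(TX)R_g(TX)\ch_g(E_p)\ \in\ \cE(\TT).
\end{equation}
\end{proposition}

\begin{proof}
Let $u$ be a rational distribution, with Fourier coefficients $c(m)$. The $m$-th coefficient of
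\begin{equation}\label{Liu}
\sum_{k\geq1}k^{j-s}g^{k\alpha}u
\end{equation}
is $\sum_kk^{j-s}c(m-k\alpha)$. For $k\geq C(1+|m|)$, the function $c(m-k\alpha)$ is a quasi-polynomial in $k$. Its degree and period are bounded, and its coefficients have polynomial growth in $m$. So the sum is a finite sum plus a combination of Hurwitz zeta functions. It has polynomial growth in $m$, locally uniformly in $s$, and its poles are positive integers. By \eqref{lef}, this proves the first assertion.

Near a point where $g^\alpha\neq1$, \eqref{Liu} is the product of $u$ by the smooth function $\Li_{s-j}(g^\alpha)$. Since $\Li_{-j}(g^\alpha)\in\cK(\TT)$, we get \eqref{ZR} from \eqref{lef} and \eqref{Rgenus}.

It remains to prove tameness along a coset $H$. We split the sum in \eqref{lef} into two parts.

First take the $\alpha$ with $h^\alpha=1$ on $H$. We write $e_{\alpha,j,p}=A_p\,r$, where $A_p$ has no pole on a generic part of $H$, and $r\in\cK(\TT')$ does not depend on $p$. The corresponding term is $A_p$ times a distribution of type \eqref{Liu} on $\TT'$. Its derivative at $s=0$ is tame along $H$, by Lemma \ref{lem:model}.

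Next let $h\in H$ be such that $h^\alpha\neq1$ for all the remaining $\alpha$. We show that their total contribution is smooth near $h$. If $f$ is holomorphic near the finite set $\{1\}\cup\{h^\alpha\}$, put
\begin{equation}
\Xi f(g)=\sum_{\alpha,j}\big((x\partial_x)^jf\big)(g^\alpha)\,e_{\alpha,j,p}(g),
\end{equation}
where the sum is over all $\alpha$. This function is meromorphic near $h$ in $\TT_\cc$, with a denominator $D$ which does not depend on $f$. By \eqref{lef}, it is holomorphic if $f$ is a polynomial.

By Runge's theorem, any $f$ is a uniform limit of polynomials on small disjoint discs around these points. Divisibility by $D$ is preserved under uniform limits. Hence $\Xi f$ is always holomorphic near $h$. Now take $f=0$ near $1$, and $f=\partial_s\Li_s|_{s=0}$ near the other points. The contribution in question is the boundary value of $\Xi f$, so it is smooth.
\end{proof}

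\section{A Proof of Theorem \ref{thm:dist}}\label{S3}

In Section \ref{s:bismut}, we recall Bismut's formulas. In Section \ref{s:res}, we construct bases of the determinant lines. In Section \ref{s:reg}, we compute on a generic part of $\TT$ and apply Theorem \ref{thm:crit}.

In this section, $L$ is assumed to be very ample, and the invariant metrics are arbitrary.

\subsection{The anomaly and immersion formulas}\label{s:bismut}

Let $Y$ be a compact K\"ahler $\TT$-manifold, and let $F$ be an equivariant Hermitian holomorphic bundle on $Y$. Let $\sigma=(\sigma_m)$ be nonzero elements of the determinants of the weight spaces $H^\bullet(Y,F)_m$, equal to $1$ for almost all $m$. Set
\begin{equation}\label{Q}
\cQ(Y,F,\sigma)(g)=\sum_mg^m\log|\sigma_m|^2+T_g(F)-\int_{Y^g}\td_g(TY)R_g(TY)\ch_g(F).
\end{equation}
We extend this definition to complexes of bundles by taking alternating sums.

We use two results of Bismut \cite[Theorems 2.5, 0.1]{B95}. The sign conventions for the secondary classes on their right-hand sides play no role here.

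\begin{theorem}[Bismut]\label{thm:bismut}
\textup{(i)} Under a change of invariant metrics, $\cQ(Y,F,\sigma)(g)$ changes by the integral over $Y^g$ of the Bott-Chern class of $\td_g(TY)\ch_g(F)$.

\textup{(ii)} Let $\iota:Y\to Y'$ be an equivariant isometric embedding of compact K\"ahler manifolds, with normal bundle $N_{Y/Y'}$. Let $\xi$ be an equivariant resolution of $\iota_*F$ by vector bundles. Equip $\xi$ with invariant metrics satisfying assumption \textup{(A)} of \cite{B95}; such metrics exist. Identify the determinant lines of $F$ and $\xi$. Then
\begin{multline}\label{imm}
\cQ(Y',\xi,\sigma)(g)-\cQ(Y,F,\sigma)(g)\\
=\int_{Y'^g}\td_g(TY')\,\mathbf T_g(\xi)-\int_{Y^g}\frac{\widetilde{\td}_g(TY,TY'|_Y)}{\td_g(N_{Y/Y'})}\ch_g(F),
\end{multline}
where $\mathbf T_g(\xi)$ is the Bott-Chern current of $\xi$, and $\widetilde\td_g$ is the Bott-Chern class of the normal sequence.
\end{theorem}

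Let $g$ lie in a generic part of $\TT$ on which $Y'^g=Y'^\TT$. Over $Y'^\TT$, all the complexes split orthogonally by weights. So $\mathbf T_g(\xi)$ is a finite sum of characters with currents as coefficients, and the Todd classes have their coefficients in $\cK(\TT)$.

Tensoring by the $p$-th power of a Hermitian line bundle on $Y'$ preserves (A). On each fixed component, it multiplies the integrands by a factor $g^{p\nu}e^{pc_1}$. Hence the right-hand side of \eqref{imm} becomes an element of $\cE(\TT)$. The same is true of the anomaly in (i).

\subsection{Monomial bases}\label{s:res}

Put $V=H^0(X,L)$, $S=\Sym V$, and $\PP=\mathrm{Proj}\,S$. The graded $S$-module $M=\bigoplus_{p\geq0}H^0(X,E_p)$ is finitely generated. Since $G$ is compact, it has a $G$-equivariant finite free resolution
\begin{equation}\label{res}
0\to F_l\to\dots\to F_0\to M\to0,\qquad F_i=\bigoplus_dS(-d)\otimes W_{i,d},
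\end{equation}
where the $W_{i,d}$ are finite dimensional representations of $G$.

We fix invariant Hermitian products on $V$ and on the $W_{i,d}$, and orthonormal bases of weight vectors. Let $x_1,\dots,x_e$ be the basis of $V$, with weights $\nu_1,\dots,\nu_e$. The monomials in the $x_j$, tensored with the basis vectors of the $W_{i,d}$, form a basis of each weight space of $F_i$ in degree $p$. Through \eqref{res}, these bases define elements
\begin{equation}
\sigma_{p,m}\in\det M_{p,m},
\end{equation}
up to sign.

\subsection{The computation on a generic part}\label{s:reg}

For a circle action on a variety with an integral model, and for a fixed bundle, the next statement is proved in \cite[\S2]{KR2}, where it is conjectured that the model is not needed.

\begin{proposition}\label{prop:reg}
On a generic part of $\TT$, the sequence $\cQ(X,E_p,\sigma_p)$ lies in $\cE(\TT)$. Moreover, for any $\sigma$, we have $\cQ(X,E,\sigma)\in\cK(\TT)$ there.
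\end{proposition}

\begin{proof}
We first treat $\PP$ with the bundles $\cO(p)$ and the monomial bases. Write $\cQ_p(\PP)$ for the corresponding function \eqref{Q}. We argue by induction on $e=\dim V$. The case $e=1$ is clear.

For $e\geq2$, let $\PP_j$ be the hyperplane $x_j=0$. The resolution of $\cO_{\PP_j}(p)$ given by multiplication by $x_j$ is compatible with the monomial bases. By Theorem \ref{thm:bismut} and the induction hypothesis,
\begin{equation}\label{hyp}
\cQ_p(\PP)-g^{\nu_j}\cQ_{p-1}(\PP)\in\cE(\TT)\qquad\text{for every }j.
\end{equation}
If $\nu_i\neq\nu_j$ for some $i,j$, we subtract the two relations. Since $g^{\nu_i}-g^{\nu_j}$ is invertible in $\cK(\TT)$, we get $\cQ_p(\PP)\in\cE(\TT)$.

If all the weights are equal to $\nu$, then $\cQ_p(\PP)=g^{p\nu}c_p$ for some constants $c_p$. By \eqref{hyp} for the trivial torus, $c_p-c_{p-1}$ is a polynomial in $p$ for large $p$. Hence so is $c_p$.

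Now \eqref{res} defines a resolution of the direct image of $E$ on $\PP$ by the bundles $\bigoplus_d\cO(-d)\otimes W_{i,d}$. After twisting by $\cO(p)$ with $p$ large, all the higher cohomology groups vanish, and the complex of global sections is the degree $p$ part of \eqref{res}. By Theorem \ref{thm:bismut},
\begin{equation}
\cQ(X,E_p,\sigma_p)-\sum_{i,d}(-1)^i\ch(W_{i,d})\,\cQ_{p-d}(\PP)\in\cE(\TT),
\end{equation}
where $\ch(W)$ denotes the character of a representation $W$. This proves the first assertion.

For the second one, note that a change of $\sigma$ adds a trigonometric polynomial to \eqref{Q}. So the same argument applies to each $\cO(d)$, $d\in\zz$, and then to $E$, with $\cK(\TT)$ in place of $\cE(\TT)$.
\end{proof}

\begin{theorem}\label{thm:unif}
We have
\begin{equation}\label{unif}
\sum_mg^m\log|\sigma_{p,m}|^2+\cT(E_p)-Z'(0,E_p)\ \in\ \cD.
\end{equation}
\end{theorem}

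\begin{proof}
By Propositions \ref{prop:heat} and \ref{prop:adams}, this sequence is tame. By \eqref{ZR} and Proposition \ref{prop:reg}, it lies in $\cE(\TT)$ on a generic part of $\TT$. We conclude by Theorem \ref{thm:crit}.
\end{proof}

The same argument applies to the constant sequence $\cT(E)-Z'(0,E)$, by the second part of Proposition \ref{prop:reg}. Together with Propositions \ref{prop:heat}--\ref{prop:adams}, this proves Theorem \ref{thm:dist}.

\section{Gram Determinants of Invariant Polynomials}\label{S4}

This section is purely algebraic. In Section \ref{s:jantzen}, we recall Jantzen's sum formula. In Section \ref{s:gross}, we use it to compute the Gram determinants of modules of covariants.

Replacing $G$ by a finite cover does not change any space of invariants. So we assume here that $G$ is the product of a simply connected group and a torus.

\subsection{Jantzen's sum formula}\label{s:jantzen}

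Let $\Phi$ be the set of roots, $\mathcal W$ the Weyl group, and $\rho$ the half sum of the positive roots. For $\lambda\in\Lambda$, let $\chi(\lambda)$ be given by Weyl's character formula. For a distribution $u$ on $\TT$, put
\begin{equation}
\langle u\rangle=\frac1{|\mathcal W|}\int_\TT u(g)\prod_{\alpha\in\Phi}(1-g^\alpha)\,dg.
\end{equation}
Then $\langle\ch W\rangle=\dim W^G$ and $\langle\cT(E)\rangle=T^G(E)$. For a representation $W$, set
\begin{equation}\label{J}
J(W)=\sum_{k\geq1}\log k\ \Big\langle\ch(W)\sum_{\alpha\in\Phi}g^{k\alpha}\Big\rangle.
\end{equation}
This is a finite sum, and it is additive in $W$.

Let $\bG$ be the split reductive group over $\zz$ of which $G$ is the standard compact form. A \emph{Hermitian lattice} is a $\bG$-module $A$, free of finite rank over $\zz$, with a $G$-invariant Hermitian product on $A_\cc$. Every representation of $G$ contains such a lattice. We denote by $\disc$ the Gram determinant of a $\zz$-basis, and we put
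\begin{equation}
\fd(A)=\sum_mg^m\log\disc(A_m).
\end{equation}

For dominant $\lambda$, let $\Delta_\lambda\subset\nabla_\lambda$ be the Weyl module and the dual Weyl module over $\zz$. They are lattices in the irreducible representation $V_\lambda$, with the same generator of the highest weight space. We give this generator norm $1$. The two lattices are dual to each other for the contravariant form, so that $\fd(\nabla_\lambda)=-\fd(\Delta_\lambda)$.

Jantzen's sum formula \cite[II.8.16--8.19]{J}, summed over all primes, reads
\begin{equation}\label{jantzen}
\fd(\nabla_\lambda)=\sum_{\alpha>0}\ \sum_{0<k<\langle\lambda+\rho,\alpha^\vee\rangle}\log k\ \chi(\lambda-k\alpha).
\end{equation}

\begin{lemma}\label{lem:jantzen}
If $\lambda\neq0$, then $\langle\fd(\nabla_\lambda)\rangle=J(V_\lambda)$.
\end{lemma}

\begin{proof}
By Weyl's formula, $\chi(\lambda)\sum_{\alpha\in\Phi}g^{k\alpha}=\sum_{\alpha\in\Phi}\chi(\lambda+k\alpha)$. Fix a $\mathcal W$-invariant Euclidean norm. Then $\langle\chi(\nu)\rangle=0$ unless $|\nu+\rho|=|\rho|$, and $|\lambda+\rho|>|\rho|$. For $\alpha>0$ and $k\in\zz$,
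\[
|\lambda+\rho-k\alpha|^2=|\lambda+\rho|^2+|\alpha|^2k\big(k-\langle\lambda+\rho,\alpha^\vee\rangle\big).
\]
So the only terms which contribute to $J(V_\lambda)$ are those which occur in \eqref{jantzen}.
\end{proof}

\subsection{The Grosshans filtration}\label{s:gross}

Let $V$, $W$ be unitary representations of $G$, with lattices $V_\zz$, $W_\zz$. We equip $\Sym V$ with the Fock product. It is $G$-invariant, the monomials $x^a$ in an orthonormal basis are orthogonal, and $|x^a|^2=a!$. With the notation of Section \ref{s:res}, put
\begin{equation}
D_p=\sum_{|a|=p}g^{\sum a_j\nu_j}\log a!,\qquad A_p=\Sym^pV_\zz\otimes W_\zz.
\end{equation}

\begin{proposition}\label{prop:gram}
We have
\begin{equation}\label{gram}
\log\disc(A_p^\bG)\doteq\big\langle D_p\ch(W)\big\rangle-J(\Sym^pV\otimes W).
\end{equation}
\end{proposition}

\begin{proof}
We compute $\langle\fd(A_p)\rangle$ in two ways.

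Let $b\in GL(V)$ preserve the weight spaces and send $(x_j)$ to a basis of $V_\zz$. Let $b_j$ be its eigenvalues, $b_j$ occurring in the weight $\nu_j$. By triangularizing $b$, we get
\[
\fd(\Sym^pV_\zz)-D_p=\sum_{|a|=p}g^{\sum a_j\nu_j}\sum_ja_j\log|b_j|^2.
\]
The generating series of the right-hand side in a variable $z$ is rational, and its denominator is a product of factors $1-zg^{\nu_j}$. The same is true for $\ch(\Sym^pV)$. Since
\[
\fd(A_p)=\fd(\Sym^pV_\zz)\ch(W)+\ch(\Sym^pV)\,\fd(W_\zz),
\]
we obtain
\begin{equation}\label{first}
\langle\fd(A_p)\rangle\doteq\big\langle D_p\ch(W)\big\rangle.
\end{equation}

For the second computation, let $\mathbf U$ be the unipotent subgroup of $\bG$ attached to the positive roots. The height of a weight $m$ is $\sum_{\alpha>0}\langle m,\alpha^\vee\rangle$. The Grosshans filtration of a $\bG$-module $B$ is formed by the largest submodules whose weights have height at most $j$. There is a natural embedding of the associated graded module
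\begin{equation}\label{hull}
\gr B\subset\mathrm{hull}(B):=\bigoplus_\lambda B^{\mathbf U}_\lambda\otimes\nabla_\lambda.
\end{equation}
We use the following result of Franjou and van der Kallen \cite[\S5]{FK}, which extends to $\zz$ a theorem of Grosshans \cite{Gr}. If $B$ is a finitely generated commutative $\zz$-algebra on which $\bG$ acts by automorphisms, then $\gr B$ is a finitely generated algebra, and $\mathrm{hull}(B)$ is a finite $\gr B$-module. The result is stated there for semisimple groups; the central torus only adds a grading.

We apply it to $B=\Sym V_\zz\oplus\bigoplus_pA_p$, where the second summand is an ideal of square zero. It follows that
\[
C=\bigoplus_p\mathrm{hull}(A_p)/\gr A_p
\]
is a finitely generated module over the finitely generated algebra $\gr\Sym V_\zz$.

The inclusion \eqref{hull} is an equality over $\mathbb Q$, so each $C_{p,m}$ is a finite group. By the Hilbert-Serre theorem, $\sum\log|C_{p,m}|\,z^pg^m$ is a rational function, whose denominator is a product of factors $1-z^dg^\nu$ with $d\geq1$. Hence $\log|C_{p,m}|$ is piecewise quasi-polynomial.

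Over $\cc$, the filtration splits orthogonally by isotypic components. So $\gr A_p$ and $\mathrm{hull}(A_p)$ are Hermitian lattices in $\Sym^pV\otimes W$, and $\fd(\gr A_p)=\fd(A_p)$. Therefore
\begin{multline}\label{second}
\fd(A_p)=\sum_\lambda\Big(\log\disc(A^{\mathbf U}_{p,\lambda})\,\chi(\lambda)+\rk(A^{\mathbf U}_{p,\lambda})\,\fd(\nabla_\lambda)\Big)\\
+2\sum_mg^m\log|C_{p,m}|.
\end{multline}
We have $A^{\mathbf U}_{p,0}=A_p^\bG$, and the rank of this module is a quasi-polynomial for large $p$. Applying $\langle\cdot\rangle$ to \eqref{second} and using Lemma \ref{lem:jantzen}, we get
\begin{equation}\label{second2}
\langle\fd(A_p)\rangle\doteq\log\disc(A_p^\bG)+J(\Sym^pV\otimes W).
\end{equation}
Equation \eqref{gram} follows from \eqref{first} and \eqref{second2}.
\end{proof}

\section{A Proof of Theorem \ref{thm:main}}\label{S5}

In Section \ref{s:koszul}, we single out a class of metrics on the determinants of a graded module. In Section \ref{s:general}, we show that the corrected invariant Quillen metrics belong to it. In Section \ref{s:end}, we compare them with the Quillen metrics of the reduction.

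\subsection{Metrics of polynomial type}\label{s:koszul}

Let $M'=\bigoplus_pM'_p$ be a finitely generated graded module over a finitely generated graded $\cc$-algebra whose degree zero part is $\cc$. Let $f=(f_1,\dots,f_r)$ be homogeneous elements of positive degrees $d_j$, such that $M'$ is finitely generated over $\cc[f]$. For large $p$, the degree $p$ part of the Koszul complex of $f$ on $M'$ is exact. So it defines a canonical element of
\[
\bigotimes_{I\subset\{1,\dots,r\}}\big(\det M'_{p-d_I}\big)^{(-1)^{|I|}},\qquad d_I=\sum_{j\in I}d_j.
\]
Given metrics on the lines $\det M'_p$, let $\kappa_p(f)$ be the logarithm of the squared norm of this element.

\begin{definition}
The metrics are \emph{of polynomial type} if $\kappa_p(f)\doteq0$.
\end{definition}

Let $\tau$ be the shift $(\tau a)_p=a_{p-1}$, and put $\nabla_f=\prod_j(1-\tau^{d_j})$. Note that $\nabla_fa\doteq0$ if and only if $a\doteq0$. The canonical element of an exact complex is multiplicative in short exact sequences. This has three consequences.

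\begin{itemize}
\item[(a)] The definition does not depend on $f$. Indeed, for another family $f'$, both $\nabla_{f'}\kappa(f)$ and $\nabla_f\kappa(f')$ are equal to $\kappa(f,f')$.
\item[(b)] Metrics of polynomial type on the terms of a finite resolution of $M'$ induce metrics of polynomial type on $M'$.
\item[(c)] If the squared metrics are multiplied by $e^{a_p}$, then $\kappa(f)$ increases by $\nabla_fa$. So if both sequences of metrics are of polynomial type, then $a_p\doteq0$.
\end{itemize}

\subsection{The invariant Quillen metrics}\label{s:general}

Set
\begin{equation}\label{cZ}
\mathcal Z_p=\frac\partial{\partial s}\Big|_{s=0}\sum_{k\geq1}k^{-s}\chi\big(X,E_p\otimes\psi^k\Theta\big)^G.
\end{equation}
We view $M^G=\bigoplus_pH^0(X,E_p)^G$ as a module over $\bigoplus_pH^0(X,L^p)^G$. In the next theorem, \textbf{Assumption (*)} is not made, and the invariant metrics on $X$, $L$, $E$ are arbitrary, that of $X$ being K\"ahler.

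\begin{theorem}\label{thm:general}
If $L$ is ample, the squared metrics $e^{-\mathcal Z_p}\|\cdot\|^2_{Q,G}$ on $\det H^0(X,E_p)^G$ are of polynomial type.
\end{theorem}

\begin{proof}
Let $L^k$ be very ample. By (a), we may take $f$ with degrees divisible by $k$. The Koszul complex then splits according to the class of $p$ modulo $k$. So it suffices to treat the pairs $(L^k,L^j\otimes E)$, and we may assume that $L$ is very ample. We use the notation of Sections \ref{S3} and \ref{S4}.

The Fock products on the terms of \eqref{res} induce metrics $|\cdot|_F$ on the lines $\det M_{p,m}$ and $\det\mathrm{Hom}_G(V_\lambda,M_p)$. By the definition of $\sigma_{p,m}$,
\begin{equation}
\sum_mg^m\log|\sigma_{p,m}|_F^2=\mathbf D_p:=\sum_{i,d}(-1)^iD_{p-d}\ch(W_{i,d}).
\end{equation}
Let $t_{p,\lambda}$ be the value of $\log(|\cdot|^2/|\cdot|_F^2)$ on $\det\mathrm{Hom}_G(V_\lambda,M_p)$. The degree $p$ part of \eqref{res} is the orthogonal sum of its isotypic components. Hence
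\begin{equation}
\sum_mg^m\log|\sigma_{p,m}|^2-\mathbf D_p=\sum_\lambda t_{p,\lambda}\,\chi(\lambda).
\end{equation}
We apply $\langle\cdot\rangle$, which is a finite combination of Fourier coefficients. By Theorem \ref{thm:unif}, on $\det M_p^G$ we get
\begin{equation}\label{QF}
\log\frac{\|\cdot\|^2_{Q,G}}{|\cdot|_F^2}=t_{p,0}+\langle\cT(E_p)\rangle\doteq\big\langle Z'(0,E_p)\big\rangle-\langle\mathbf D_p\rangle.
\end{equation}

Now choose $\bG$-lattices in $V$ and in the $W_{i,d}$. The maps in \eqref{res} need not preserve them. The algebra $(\Sym V_\zz)^\bG$ is finitely generated, and the $F_{i,\zz}^\bG$ are finite modules over it \cite[\S\S2--3]{FK}. Let $f$ be a family of homogeneous generators of positive degrees.

The homology of the Koszul complex of $f$ on $F_{i,\zz}^\bG$ is finitely generated over $\zz$. So this complex is exact over $\zz$ in large degrees. If we give norm $1$ to the integral generators of the determinants, then $\kappa_p(f)=0$ for large $p$. By (b), the metrics $|\cdot|_\zz$ induced on $\det M_p^G$ are of polynomial type.

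By Proposition \ref{prop:gram} and the additivity of $J$,
\begin{equation}\label{FZ}
\log\frac{|\cdot|_F^2}{|\cdot|_\zz^2}=\sum_i(-1)^i\log\disc\big((F_{i,\zz}^\bG)_p\big)\doteq\langle\mathbf D_p\rangle-J(M_p).
\end{equation}

Finally, for large $p$ and all $k\geq1$,
\[
\chi(X,E_p\otimes\psi^k\mathfrak g_\cc)^G=\Big\langle\ch(M_p)\sum_{\alpha\in\Phi}g^{k\alpha}\Big\rangle+\dim\TT\cdot\dim M_p^G.
\]
Therefore $\mathcal Z_p\doteq\langle Z'(0,E_p)\rangle-J(M_p)$. Adding \eqref{QF} and \eqref{FZ}, we obtain
\[
\log\big(\|\cdot\|^2_{Q,G}/|\cdot|^2_\zz\big)\doteq\mathcal Z_p,
\]
which proves the theorem.
\end{proof}

\subsection{The comparison with the reduction}\label{s:end}

We now make \textbf{Assumption (*)}. Let $f$ be a family of homogeneous generators of $\bigoplus_pH^0(X,L^p)^G$, of positive degrees. The points of $\mu^{-1}(0)$ are semistable. So the $f_j$ descend to sections of $L_G^{d_j}$ without common zero, and their Koszul complex $\mathscr K$ is an exact complex of bundles on $X_G$.

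The isomorphisms \eqref{GSiso} commute with multiplication by the $f_j$. So for large $p$, the complex of global sections of $\mathscr K\otimes L_G^p\otimes E_G$ is the degree $p$ part of the Koszul complex of $M^G$. By the anomaly formula for exact complexes \cite[I, Theorem 0.3]{BGS}, the metrics $\|\cdot\|_{Q,X_G}$ satisfy
\begin{equation}
\kappa_p(f)=\pm\int_{X_G}\td(TX_G)\,\widetilde{\ch}(\mathscr K)\,\ch(E_G)\,e^{pc_1(L_G)},
\end{equation}
where the characteristic forms are those of the given metrics. This is a polynomial in $p$, so these metrics are of polynomial type. By Theorem \ref{thm:general} and (c),
\begin{equation}\label{deltaZ}
\delta_p(E)\doteq\mathcal Z_p.
\end{equation}

By the Riemann-Roch theorem, $\chi(X_G,(E_p\otimes\psi^k\Theta)_G)$ is a polynomial in $(p,k)$. Hence $\mathcal Z_p-\fz_p'(0)$ is a polynomial in $p$. The proof of Theorem \ref{thm:main} is complete.

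\begin{remark}
Suppose only that $\mu^{-1}(0)\neq\emptyset$. Take $E=\cc$, and replace $L$ by a power which descends to the GIT quotient. This quotient has rational singularities \cite{Bo}. So if $Y$ is any projective resolution of it, the cohomology of the pull-back of $L_G^p$ to $Y$ is $H^0(X,L^p)^G$ for large $p$. The above proof then gives \eqref{deltaZ}, with $Y$ in place of $X_G$, for any choice of metrics on $Y$.
\end{remark}

\section{The Asymptotics of the Invariant Torsion}\label{S6}

In Section \ref{s:toep}, we recall the asymptotics of the map $\varrho_p$. In Sections \ref{s:asy} and \ref{s:flat}, we prove Theorems \ref{thm:asy} and \ref{thm:flat}. In Section \ref{s:ex}, we check the formulas on two examples. We make \textbf{Assumption (*)}, and we use the metrics of the Introduction.

\subsection{The determinant of the restriction map}\label{s:toep}

By definition,
\begin{equation}\label{split}
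\delta_p(E)=T^G(E_p)-T(X_G,L_G^p\otimes E_G)-\log\det(\varrho_p\varrho_p^*).
\end{equation}
By Ma and Zhang \cite[Introduction and \S4]{MZ}, there is a constant $c>0$ such that
\[
\mathcal A_p=c\,p^{-\dim G/2}\varrho_p\varrho_p^*
\]
is a Toeplitz operator on $X_G$ with principal symbol $1$. In particular, $\|\mathcal A_p-1\|=\cO(p^{-1})$. Hence for every $l$,
\begin{equation}
\log\det\mathcal A_p=\sum_{j=1}^l\frac{(-1)^{j-1}}j\mathrm{Tr}\big[(\mathcal A_p-1)^j\big]+\cO(p^{\dim X_G-l-1}).
\end{equation}
Toeplitz operators form an algebra, and their traces have expansions in integral powers of $p$ \cite[Chapter 7]{MM}. So there are constants $\gamma_j(E)$ such that
\begin{equation}\label{logdet}
\log\det(\varrho_p\varrho_p^*)\sim\frac{\dim G}2\dim H^0(X,E_p)^G\,\log p+\sum_{j\leq\dim X_G}\gamma_j(E)\,p^j.
\end{equation}

The $\gamma_j(E)$ are integrals of local quantities. Indeed, the symbols of a Toeplitz operator are determined recursively, by local formulas, from the expansion of its kernel on the diagonal. The formulas for products and traces are local as well. The kernel of $\varrho_p\varrho_p^*$ is the restriction of the invariant Bergman kernel to $\mu^{-1}(0)$. By \cite[Theorem 0.2]{MZ}, its coefficients depend on $E$ only through universal polynomials in the curvature and the moment of $E$ and their derivatives.

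\subsection{A proof of Theorem \ref{thm:asy}}\label{s:asy}

Let $c(p,k)$ be the $k$-th coefficient of $\fz_p(s)$. By \eqref{lef}, it is piecewise quasi-polynomial. Let $p$ be large, and let $p$ and $k\geq1$ lie in fixed classes modulo suitable integers $l'$ and $l$. Then $c(p,k)$ is a finite sum of terms
\begin{equation}
P(p,k)\,\mathbf 1_{\{k\geq ap+b\}},
\end{equation}
where $P$ is a polynomial, $a\geq0$, and $ap+b$ is a positive integer in the class of $k$.

For fixed $k$, we have $c(p,k)=0$ for large $p$, by \eqref{GSiso} applied to the virtual bundle $E\otimes\psi^k\Theta$. So the terms with $a=0$ add up to zero. Therefore $\fz_p(s)$ is a finite linear combination of functions
\[
p^i\sum_{m\geq0}(ap+b+lm)^{j-s},\qquad a>0,\quad i,j\in\nn.
\]
Their values at $s=0$ are polynomials in $p$. By the Euler-Maclaurin formula, uniformly for $s$ near $0$,
\begin{equation}
\fz_p(s)\sim p^{-s}\sum_{j\leq d}\beta_j(s)\,p^j,
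\end{equation}
where the $\beta_j$ are holomorphic near $0$. Differentiating at $s=0$, we get
\begin{equation}\label{zexp}
\fz_p'(0)\sim-\fz_p(0)\log p+\sum_{j\leq d}\beta_j'(0)\,p^j.
\end{equation}
Theorem \ref{thm:asy} follows from \eqref{main}, \eqref{split}, \eqref{logdet} and \eqref{zexp}.

\subsection{A proof of Theorem \ref{thm:flat}}\label{s:flat}

By Borel's fixed point theorem, every component of $X^g$, $g\in\TT$, contains a point of $X^\TT$. So if $e^Kx=x$ with $K\in\ft$, the loop $\tau\in[0,1]\mapsto e^{\tau K}x$ is contractible.

Since $\pi_1(\TT)\to\pi_1(G)$ is surjective, parallel transport along the orbits therefore defines an action of $G$ on $F$, whose moment vanishes. By compactness, there is also $\varepsilon>0$ with the following property. If $g\in\TT$, and if $\gamma$ is a geodesic of length less than $\varepsilon$ from $x$ to $g^{-1}x$, then
\begin{equation}\label{hol}
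g\circ\tau_\gamma=\mathrm{Id}\quad\text{on }F_x,
\end{equation}
where $\tau_\gamma$ is the parallel transport along $\gamma$.

\begin{lemma}\label{lem:flat}
As $p\to+\infty$, we have $T^G(E_p\otimes F)-\rk(F)\,T^G(E_p)=\cO(p^{-\infty})$.
\end{lemma}

\begin{proof}
Let $\vartheta_p(t,g)$ be $\str[Nge^{-t\Box}]$ for $E_p\otimes F$, minus $\rk(F)$ times the same quantity for $E_p$. We write the heat kernels as sums over homotopy classes of paths, using the heat kernel $\widetilde P_t$ of $E_p$ on the universal cover. This gives
\[
\vartheta_p(t,g)=\int_X\sum_\gamma\str\big[Ng\widetilde P_t(\gamma)\big]\big(\mathrm{Tr}[g\circ\tau_\gamma]-\rk F\big)\,dv_X(x),
\]
where $\gamma$ goes from $x$ to $g^{-1}x$. By \eqref{hol}, only the classes of length at least $\varepsilon$ contribute.

By the Lichnerowicz formula, $2\Box$ is a Bochner Laplacian plus an endomorphism of norm $\cO(p)$. So $|\widetilde P_t|$ is bounded by $e^{Cpt}$ times the scalar heat kernel \cite{HSU}. The Gaussian upper bound for the latter, and the at most exponential growth of $\pi_1(X)$, give
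\begin{equation}\label{small}
|\vartheta_p(t,g)|\leq Ce^{Cpt-c/t}\qquad\text{for }t\leq1.
\end{equation}
The same domination shows that the traces of $e^{-\Box/p}$ are $\cO(p^n)$. For large $p$, we have $\Box\geq cp$ in positive degrees \cite{BV}, and $N$ vanishes in degree $0$. Hence
\begin{equation}\label{large}
|\vartheta_p(t,g)|\leq Cp^ne^{-cpt}\qquad\text{for }t\geq1/p.
\end{equation}

The difference of the torsions is $-\int_0^\infty\langle\vartheta_p(t,\cdot)\rangle\,dt/t$. We estimate it by \eqref{small} for $t\leq p^{-3/4}$, and by \eqref{large} for $t\geq p^{-3/4}$.
\end{proof}

The lemma also applies to $X_G$, with the trivial group and the flat bundle $F_G$. Since the curvature and the moment of $F$ vanish, we have $\gamma_j(E\otimes F)=\rk(F)\gamma_j(E)$ in \eqref{logdet}. So by \eqref{split},
\begin{equation}\label{rapid}
\delta_p(E\otimes F)-\rk(F)\,\delta_p(E)=\cO(p^{-\infty}).
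\end{equation}

On the other hand, $\ch_g(F)=\rk F$ on $X^\TT$. By \eqref{lef}, twisting by $F$ multiplies $\mathcal Z_p$ by $\rk F$. By \eqref{deltaZ}, the left-hand side of \eqref{rapid} is thus a quasi-polynomial for large $p$. As it tends to $0$, it vanishes for large $p$. This proves Theorem \ref{thm:flat}.

\subsection{Two examples}\label{s:ex}

On $\PP^1$ with the bundle $\cO(a)$, $a\geq0$, the nonzero eigenvalues of $\Box$ are proportional to $k(k+a+1)$, $k\geq1$. In each degree, the corresponding eigenspace is the irreducible representation of dimension $a+2k+1$. In both examples below, $E$ is trivial and $X_G$ is a point.

\smallskip
\textbf{1.} Let $G=S^1$ act on $X=\PP^1$ by rotations, with $L=TX$. Then $T^G(L^p)\doteq\log(2p+1)!$. The invariant section $(x_1x_2)^p$ has squared norm $p!^2/(2p+1)!$, up to a factor $ab^p$. Hence
\[
\delta_p\doteq2\log p!.
\]
On the other hand, \eqref{defect} gives $\fz_p(s)=2\sum_{k>p}k^{-s}$. So $\fz_p'(0)=2\log p!-\log2\pi$, in agreement with \eqref{main}.

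\smallskip
\textbf{2.} Let $G=SO(3)$ act on $X=(\PP^1)^3$, with $L=\det TX$. By the K\"unneth and Clebsch-Gordan formulas,
\[
T^G(L^p)\doteq-3\sum_{k=1}^p\log\big(k(k+2p+1)\big).
\]
The invariant section is the $p$-th power of the product of the three $2\times2$ determinants. By the classical evaluation of the theta graph, its squared norm is $(3p+1)!\,p!^3/(2p+1)!^3$, up to a factor $ab^p$. Hence
\[
\delta_p\doteq-2\log(3p+1)!.
\]

The invariant Euler characteristics of $L^p\otimes\psi^k(\cdot)$ are as follows.
\[
\begin{array}{c|ccc}
&k\leq p&p<k\leq3p+1&k>3p+1\\ \hline
TX-T^*X&0&3&0\\
\mathfrak g_\cc&3&0&1
\end{array}
\]
Since $\rk\Theta=3$, we get $\fz_p(s)=-2\sum_{k>3p+1}k^{-s}$. So $\fz'_p(0)=-2\log(3p+1)!+\log2\pi$, again in agreement with \eqref{main}. This example shows that the summand $\mathfrak g_\cc$ cannot be omitted.

\end{document}
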